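\documentclass[a4paper,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{notn}[thm]{Notation}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\hJ}{\widehat{J}}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}

\title{The flux conjecture for open symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the flux conjecture, with compact supports, for every open symplectic manifold in which holomorphic curves of bounded area cannot escape to infinity. This covers all geometrically bounded manifolds and all manifolds with convex boundary. We also show that every connected overtwisted contact manifold is the concave boundary of a compact symplectic manifold for which the conjecture fails.
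\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n$, without boundary. Denote by $\Symp_c(M)$ its group of compactly supported symplectomorphisms and by $\Ham_c(M)$ the subgroup of time-one maps of compactly supported Hamiltonians. A compactly supported symplectic isotopy is generated by a family of closed one-forms $\sigma_t$, and its flux is the class of $\int_0^1\sigma_t\,dt$ in $H^1_c(M;\rr)$. The fluxes of loops form the \emph{flux group}
$$\Gamma\subset H^1_c(M;\rr).$$

The flux conjecture asks whether $\Gamma$ is discrete, which amounts to asking whether a $C^1$-limit of Hamiltonian diffeomorphisms is Hamiltonian. The following is known.

\begin{enumerate}
\item (Banyaga \cite{Banyaga}) The group $\Gamma$ is discrete if $[\omega]$ is integral, or if $M$ is closed and K\"ahler.
\item (Lalonde, McDuff and Polterovich \cite{LMP1}) For closed $M$, it is discrete if $\omega(\pi_2(M))$ is discrete, or if the minimal Chern number is zero or at least $2n$. These authors point out that many of their results carry over to compact supports.
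\item (Ono \cite{Ono}) It is discrete for every closed $M$.
\item (Lu \cite{Lu1}) The topological rigidity of Hamiltonian loops \cite{LMP2} extends to a class of semipositive, geometrically bounded open manifolds. Already for closed manifolds, this rigidity bounds the rank of $\Gamma$ without giving its discreteness.
\item (McDuff \cite{McDuff84}) There are open manifolds for which $\Gamma$ is not discrete.
\end{enumerate}

Ono's proof compares two computations of Floer--Novikov homology. If a small class $a\neq0$ belonged to $\Gamma$, the time-one map of a small closed one-form in this class would be Hamiltonian. The Novikov homology of $a$ would then have the same rank as the ordinary homology of $M$, whereas its rank is strictly smaller.\\

This paper deals with open, that is non-compact, manifolds. McDuff observes in \cite[footnote 12]{McDuffSurvey} that no control at infinity was imposed in her examples, and she expects Ono's argument to extend under strong enough control. We confirm the expected discreteness, by a different argument. The only control that we need is the one that makes Gromov's compactness theorem available.

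\begin{defn}
\label{defn:conf}
An $\omega$-tame almost complex structure $J$ on $M$ is \emph{confining} if, for every compact set $K\subset M$ and every $E>0$, there is a compact set $K'\subset M$ with the following property. If $\Sigma$ is a compact connected nodal Riemann surface with non-empty boundary, and $v:\Sigma\to M$ is a $J$-holomorphic map with $v(\partial\Sigma)\subset K$ and $\int v^*\omega\leq E$, then $v(\Sigma)\subset K'$.
\end{defn}

\begin{rems}
\label{rems:conf}
Both of the usual conditions at infinity imply this one (see Lemma~\ref{lem:examples}).
\begin{description}
\item[(i)] The manifold $M$ is \emph{geometrically bounded} \cite{ALP,Sikorav} if there are an almost complex structure $J$, a complete metric and a constant $c>0$ such that the sectional curvature is at most $c$, the injectivity radius is at least $1/c$, and
\begin{equation}
\label{eq:bounded}
|\omega(\xi,\xi')|\leq c\,|\xi|\,|\xi'|,\qquad \omega(\xi,J\xi)\geq |\xi|^2/c
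\end{equation}
for all tangent vectors $\xi,\xi'$. Such a $J$ is confining.
\item[(ii)] A tame $J$ is confining if some proper function $M\to[0,+\infty)$ is plurisubharmonic, not necessarily strictly, outside a compact set. This applies to the interior of a compact symplectic manifold with convex contact type boundary, and to a holomorphically convex complex manifold with an arbitrary K\"ahler form.
\end{description}
\end{rems}

Our argument departs from the closed case in the following ways.
\begin{description}
\item[(i)] We do not compare ranks. They may be infinite, and Novikov homology does not detect the kernel of $H^1_c(M;\rr)\to H^1(M;\rr)$. We use instead the holomorphic sections of the fibration over $S^2$ defined by a loop, as Seidel \cite{Seidel} and Lalonde, McDuff and Polterovich \cite{LMP2} do for Hamiltonian loops.
\item[(ii)] When the flux is not zero, the coupling form of this fibration need not be closed, and the homology class of a section no longer bounds its energy. For small flux, we absorb the error into the energy. Estimates of this kind go back to L\^e and Ono \cite{LeOno}, and were used for Lagrangian submanifolds by Damian \cite{Damian} and Gadbled \cite{Gadbled}. Ours comes from the monotonicity lemma, and its constants do not depend on the loop.
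\item[(iii)] The sections through a point far from the support of the loop can be listed. In a suitable homology class of the universal cover, we find exactly one through a first such point and none through a second one. This contradicts the invariance of their number.
\end{description}

Fix a complete metric on $M$ and write $\|\alpha\|$ for the supremum norm of a one-form $\alpha$.

\begin{thm}
\label{thm:main}
Let $(M,\omega)$ be a connected open symplectic manifold which admits a confining almost complex structure.
\begin{description}
\item[(1)] For every compact set $K_0\subset M$ there is $\varepsilon>0$ such that, if $\alpha$ is a closed one-form supported in $K_0$ with $\|\alpha\|<\varepsilon$ and $[\alpha]\in\Gamma$, then $[\alpha]=0$ in $H^1_c(M;\rr)$.
\item[(2)] If $M$ is geometrically bounded, with the metric and the constant $c$ of Remark~\ref{rems:conf}~(i), then $\varepsilon$ can be chosen to depend only on $c$ and $n$. In particular it is independent of $K_0$.
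\item[(3)] The natural map $\Gamma\to H^1(M;\rr)$ is injective.
\end{description}
\end{thm}

There is no assumption on $[\omega]$ or on the first Chern class, and $M$ may have infinite topological type.

\begin{cor}
\label{cor:closed}
Under the same hypothesis, $\Gamma$ meets every finite-dimensional subspace of $H^1_c(M;\rr)$ in a discrete subgroup. If a sequence in $\Ham_c(M)$ has its supports in a fixed compact set and converges in the $C^1$-topology to $\varphi\in\Symp_c(M)$, then $\varphi\in\Ham_c(M)$.
\end{cor}

The flux conjecture thus holds for compact manifolds with convex boundary. Our second result shows that ``convex'' cannot be weakened to ``of contact type''. What it adds to McDuff's examples is a prescribed boundary and a prescribed group.

\begin{thm}
\label{thm:concave}
Let $Y$ be a closed connected overtwisted contact manifold of dimension $2n-1\geq3$, and let $G$ be a finitely generated dense subgroup of $\rr$. There is a compact connected symplectic manifold with concave boundary $Y$ whose interior $M$ carries a non-zero integral class $e\in H^1_c(M;\rr)$ such that
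$$\Gamma\cap\rr e=Ge.$$
In particular, $\Ham_c(M)$ is not closed in $\Symp_c(M)$, even for $C^\infty$-convergence with supports in a fixed compact set.
\end{thm}

These results are proved in Section~\ref{sec:proofs}. Virtual techniques enter only through Theorem~\ref{thm:GW}, and are not needed when $\dim M=4$.

\section{Flux and holomorphic curves}
\label{sec:recall}

We gather here the standard results on which the proofs rest.\\

The vector field $X_\sigma$ of a one-form $\sigma$ is defined by $\omega(X_\sigma,\cdot)=\sigma$. Isotopies start at the identity and are supported in a compact set. The flux is additive under composition. Its value on a closed curve is, up to a sign convention, the symplectic area swept out by this curve.

\begin{prop}[Banyaga \cite{Banyaga}, see also {\cite[Section 10.2]{MS1}}]
\label{prop:Banyaga}
The endpoint of a symplectic isotopy belongs to $\Ham_c(M)$ if and only if the flux of the isotopy belongs to $\Gamma$.
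\end{prop}

We use the monotonicity lemma in its local form.

\begin{lem}[see Sikorav {\cite[Proposition 4.3.1]{Sikorav}}]
\label{lem:mono}
Given $c>0$ and a dimension, there are $r_0,\kappa>0$ with the following property. Let $p$ be a point of a complete Riemannian manifold of that dimension. Suppose that the ball $B(p,1/c)$ carries a symplectic form and an almost complex structure, and that the bounds of Remark~\ref{rems:conf}~(i) hold on this ball. Let $r\leq r_0$. Then every non-constant compact connected holomorphic curve through $p$, whose boundary is empty or lies outside $B(p,r)$, has Riemannian area at least $\kappa r^2$ in $B(p,r)$.
\end{lem}

Every almost complex structure is locally tamed by a symplectic form. The conclusion therefore holds with uniform constants when $p$ varies in a compact subset of any almost complex manifold, or in the preimage of this subset in a covering space.

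\begin{lem}
\label{lem:examples}
In both cases of Remarks~\ref{rems:conf}, the structure $J$ is confining.
\end{lem}

\begin{proof}
Let $v$ be as in Definition~\ref{defn:conf}. In case (i), suppose that $v$ reaches a point at distance $2Nr_0$ from $K$. Being connected, it passes through points at distances $2r_0,4r_0,\dots,2Nr_0$ from $K$, so its area is at least $N\kappa r_0^2$. By (\ref{eq:bounded}), this bounds $N$ in terms of $E$. Closed bounded sets are compact since the metric is complete.

In case (ii), let $h$ be the function, and choose $m\geq\max_Kh$ such that $h$ is plurisubharmonic on $\{h>m\}$. If the maximum of $h\circ v$ were greater than $m$, it would be attained on an open and closed subset of $\Sigma$ disjoint from $\partial\Sigma$. This is impossible, so we can take $K'=\{h\leq m\}$.
\end{proof}

Finally, we need the fact that a genus zero Gromov--Witten count with one point constraint does not depend on the point. A \emph{stable curve} will always mean a holomorphic stable map of genus zero.

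\begin{thm}[Fukaya and Ono \cite{FO}]
\label{thm:GW}
Let $V$ be a symplectic manifold without boundary, with a tame almost complex structure. Let $A\in H_2(V;\zz)$ satisfy $c_1(A)=2$, and let $\gamma:[0,1]\to V$ be a smooth path. Assume that:
\begin{description}
\item[a)] the stable curves of class $A$ which meet $\gamma$ lie in one compact subset of $V$;
\item[b)] exactly one of them passes through $\gamma(0)$, and it is a sphere $S^2\times\{x\}$ in an open subset of $V$ isomorphic to a product $S^2\times U$ of almost complex manifolds.
\end{description}
Then some stable curve of class $A$ passes through $\gamma(1)$.
\end{thm}

\begin{rem}
In \cite{FO} the target is closed, so let us explain how this form is obtained. Kuranishi charts are constructed near individual stable maps. The symplectic form and the closedness of the target serve to make the moduli space compact (compare \cite{Lu2} for open targets). The space of stable curves of class $A$ with one marked point has virtual dimension $\dim V+2c_1(A)-4=\dim V$. Consider the pairs formed by $r\in[0,1]$ and such a curve whose marked point is mapped to $\gamma(r)$. By a) and Gromov's theorem they form a compact space. It has an oriented Kuranishi structure of dimension one, with boundary over $r=0,1$.

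The normal operator of the sphere in b) is the standard $\bar\partial$ operator on a trivial bundle. Hence this sphere is regular, has no automorphisms, and the evaluation map is a local diffeomorphism near it. The boundary over $r=0$ thus counts $\pm1$. Since the total count of the boundary is zero, the boundary over $r=1$ is not empty.

If $\dim V\leq6$, then $V$ is semipositive, and the same argument can be carried out with a small generic perturbation of the almost complex structure, as in \cite[Chapter 6]{MS2}.
\end{rem}

\section{The fibration associated with a loop}
\label{sec:fibration}

In this section $M$ is open, $J$ is a confining almost complex structure, and $\alpha$ is a closed one-form supported in a compact set $K_0$. We assume that
$$[\alpha]\in\Gamma\quad\text{and}\quad[\alpha]\neq0\ \text{ in } H^1_c(M;\rr).$$
In Sections~\ref{sec:prelim} and~\ref{sec:coupling} we construct an almost complex manifold $\tP$ fibered over $S^2$ and a class $A$ of sections. In Sections~\ref{sec:energy} and~\ref{sec:compact} we control the stable curves of class $A$ when $\alpha$ is either small or exact.

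\subsection{Preliminary results}
\label{sec:prelim}

\begin{lem}
\label{lem:normal}
There is a smooth loop $(\psi_t)_{t\in\rr/\zz}$ of symplectomorphisms generated by $\alpha+dH_t$, where $H:\rr/\zz\times M\to\rr$ has compact support.
\end{lem}

\begin{proof}
The flow $(\varphi_t)_{t\in[0,1]}$ of $X_\alpha$ has flux $[\alpha]$, so $\varphi_1$ is Hamiltonian by Proposition~\ref{prop:Banyaga}. Let $(h_t)$ be an isotopy ending at $\varphi_1^{-1}$, generated by a compactly supported Hamiltonian $F_t$ which vanishes for $t$ near $0$ and $1$. Take $\psi_t=\varphi_t\circ h_t$ and $H_t=F_t\circ\varphi_t^{-1}$.
\end{proof}

We have no control on the size of $H$ or on its support. Choose a compact submanifold $K\subset M$ of codimension zero whose interior contains $K_0$ and the supports of all the $H_t$. The complement of $K$ has finitely many components. After adding to $K$ those which are relatively compact, we may assume that none of them is.

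\begin{notn}
We denote by $\tM$ the universal cover of $M$, and by $\tK$ and $\tK_0$ the preimages of $K$ and $K_0$. Forms, functions, metrics and almost complex structures keep their names when they are lifted. Let $\theta:\tM\to\rr$ be a primitive of $\alpha$. It is locally constant outside $\tK_0$.
\end{notn}

\begin{lem}
\label{lem:twopoints}
The function $\theta$ is not constant on $\tM\setminus\tK$.
\end{lem}

\begin{proof}
Otherwise we may assume that $\theta$ vanishes on this set. For every deck transformation $g$, the function $\theta\circ g-\theta$ is constant, and it vanishes on the non-empty set $\tM\setminus\tK$. So $\theta$ descends to a primitive of $\alpha$ supported in $K$, contrary to $[\alpha]\neq0$.
\end{proof}

After adding a constant to $\theta$, we can therefore fix two components $U_0$ and $U_1$ of $\tM\setminus\tK$ such that
\begin{equation}
\label{eq:U}
\theta|_{U_0}=0\qquad\text{and}\qquad\theta|_{U_1}=b>0.
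\end{equation}
Each $U_i$ covers a component of $M\setminus K$. Its image is thus not contained in any compact subset of $M$.

\subsection{The coupling form}
\label{sec:coupling}

Let $S^2=\cc\cup\{\infty\}$, with its complex structure $j$ and a round metric whose area form $\rho$ has total area $1$. Write $z=e^{2\pi(s+it)}$ and put $D_k=\{|z|\leq e^{2\pi k}\}$.

Let $P\to S^2$ be the fibration obtained by gluing $\cc\times M$, with coordinates $(z,x)$, to $(S^2\setminus D_3)\times M$, with coordinates $(z,y)$, by the rule
$$x=\psi_t(y)\qquad(s>3).$$
Unless otherwise stated we work in the first chart. Fix a non-decreasing smooth function $\chi_1$ equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$, and put $\chi_2(s)=\chi_1(s-2)$. Define
$$\sigma_z=\chi_1(s)\,\alpha+\chi_2(s)\,dH_t,\qquad\tau=\omega-dt\wedge\sigma_z.$$
Here $dH_t$ is the differential along $M$. We use two different cut-off functions so that $H$ does not appear over $D_2$.

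The form $\tau$ restricts to $\omega$ on the fibers. Its kernel is the horizontal plane spanned by $\partial_s$ and $\partial_t+X_{\sigma_z}$. For $s>3$ this plane is tangent to $\{y=\text{constant}\}$, so that $\tau=y^*\omega$. Hence $\tau$ extends to all of $P$.

The space of tame almost complex structures is contractible. We can therefore choose a smooth family $(J_z)_{z\in\cc}$ of them such that $J_z=J$ for $z\in D_3$, $J_z=(\psi_t)_*J$ for $s\geq4$, and $J_z=J$ outside $K$ for all $z$. Let $\hJ$ be the almost complex structure which is equal to $J_z$ on the fibers and satisfies
$$\hJ\partial_s=\partial_t+X_{\sigma_z}.$$
It is the product $j\oplus J$ over $D_0$, and also, in the second chart, for $s\geq4$. So it is defined on all of $P$, and the projection to $S^2$ is holomorphic. If $\xi^v$ denotes the vertical component of a vector $\xi$, we have
\begin{equation}
\label{eq:positive}
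\tau(\xi,\hJ\xi)=\omega(\xi^v,J_z\xi^v)\geq0.
\end{equation}
It follows that $\tau+F\rho$ tames $\hJ$ wherever the function $F$ is positive.

The lift of the isotopy $(\psi_t)$ to $\tM$ fixes $\tM\setminus\tK$ pointwise. Its time-one map is a deck transformation with fixed points, hence the identity. The lifted loop defines, in the same way as above, a fibration $\tP\to S^2$ with fiber $\tM$, which is a covering of $P$. We equip it with the lift of a complete metric on $P$. Since
$$d\tau=-\,ds\wedge dt\wedge(\chi_1'\alpha+\chi_2'\,dH_t),$$
the two-form
\begin{equation}
\label{eq:Omega}
\Omega=\tau+\bigl(\chi_1'(s)\,\theta+\chi_2'(s)\,H_t\bigr)\,ds\wedge dt
\end{equation}
is closed on $\tP$.

If $L\subset M$ is a compact set containing $K$, it is preserved by the loop. We denote by $P_L\subset P$ the compact subfibration with fiber $L$ and by $\tP_L$ its preimage in $\tP$. We have
\begin{equation}
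\label{eq:product}
\tP\setminus\tP_K=S^2\times(\tM\setminus\tK),\qquad\text{where }\ \hJ=j\oplus J\ \text{ and }\ \tau=\omega.
\end{equation}
Let $A\in H_2(\tP;\zz)$ be the class of $S^2\times\{x\}$ for $x\in U_0$. By (\ref{eq:U}) and (\ref{eq:Omega}),
$$\Omega(A)=0\qquad\text{and}\qquad c_1(A)=2.$$

\subsection{The energy of a stable curve}
\label{sec:energy}

Let $f$ be a stable curve of class $A$ in $(\tP,\hJ)$. Its projection to $S^2$ is holomorphic of degree one. So exactly one component of $f$ is a section, which we write $z\mapsto(z,u(z))$ in the first chart, and the others lie in fibers. We call
$$E(f)=\int f^*\tau$$
the \emph{energy} of $f$. By (\ref{eq:positive}), the integrand is non-negative. As $\int f^*\Omega=\Omega(A)=0$, we get
\begin{equation}
\label{eq:identity}
E(f)=-\int_{\rr\times\rr/\zz}\bigl(\chi_1'(s)\,\theta(u)+\chi_2'(s)\,H_t(u)\bigr)\,ds\,dt.
\end{equation}
In general $\theta$ is unbounded, and this identity alone does not bound the energy. The next lemma is the main estimate.

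\begin{lem}
\label{lem:osc}
There are $\varepsilon_1,C>0$, depending only on $\omega$, $J$, the metric of $M$ and $K_0$, with the following property. If $\|\alpha\|<\varepsilon_1$ and $f$ is a stable curve of class $A$ through $(0,x)$, then
$$|\theta(u(z))-\theta(x)|\leq C\,\|\alpha\|\,(E(f)+1)\qquad\text{for all }z\in D_1.$$
If $M$ is geometrically bounded, $\varepsilon_1$ and $C$ depend only on $c$ and $n$.
\end{lem}

\begin{proof}
In this proof, $D_2\times\tM$ carries the product metric. Let $N\subset\tM$ be the $1$-neighbourhood of $\tK_0$. Since $K_0$ is compact, the bounds of Remark~\ref{rems:conf}~(i) hold on $N$ for some constant $c$. In the geometrically bounded case we take the given constant. All the constants below depend only on $c$ and $n$.

Over $D_2$ we have $\sigma_z=\chi_1(s)\alpha$ and $J_z=J$. By (\ref{eq:bounded}), $J$ is bounded on $N$ and $|X_\alpha|$ is at most a constant times $\|\alpha\|$. So on $D_2\times N$ the tensors $\tau-\omega$ and $\hJ-j\oplus J$ are bounded by a constant times $\|\alpha\|$. If $\varepsilon_1$ is small enough, both $\omega+\rho$ and $\tau+\rho$ therefore tame $\hJ$ there, with uniform bounds as in (\ref{eq:bounded}). This has two consequences.
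\begin{itemize}
\item The form $\omega+\rho$ is closed, so Lemma~\ref{lem:mono} applies to $\hJ$, with uniform constants $r_0,\kappa$, at every point of $D_1\times\tK_0$. We fix $r\leq\min(r_0,1)$ smaller than the distance from $D_1$ to $\partial D_2$.
\item The area of the part of $f$ in $D_2\times N$ is at most a constant $C_1$ times the integral of $\tau+\rho$ on this part. It is thus at most $C_1(E(f)+1)$.
\end{itemize}

Let $Z\subset D_1\times\tM$ be the part of the image of $f$ over $D_1$. It is the union of the graph of $u|_{D_1}$ and of the trees of spheres attached to this graph. It is therefore connected, and $\theta(Z)$ is an interval containing $\theta(x)$ and $\theta(u(z))$ for all $z\in D_1$. We have to bound the length of this interval.

Take a maximal set of points $p_1,\dots,p_k$ in the compact set $Z\cap(D_1\times\tK_0)$ whose mutual distances are at least $2r$. The balls $B(p_i,r)$ are disjoint and contained in $D_2\times N$. Each $p_i$ lies on a non-constant component of $f$, and the part of this component over $D_2$ has no boundary in $B(p_i,r)$. Hence
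$$k\,\kappa r^2\leq C_1(E(f)+1).$$
By maximality, the balls $B(p_i,2r)$ cover $Z\cap(D_1\times\tK_0)$. Since $d\theta=\alpha$, each of them is mapped by $\theta$ into an interval of length $4r\|\alpha\|$. Outside $\tK_0$ the function $\theta$ is locally constant, so it takes only countably many values there. The length of $\theta(Z)$ is thus at most
$$4rk\,\|\alpha\|\leq\frac{4C_1}{\kappa r}\,\|\alpha\|\,(E(f)+1).\qedhere$$
\end{proof}

We set
\begin{equation}
\label{eq:epsilon}
\varepsilon=\min\Bigl(\varepsilon_1,\frac1{2C}\Bigr).
\end{equation}
This number does not depend on $\alpha$, $H$ or $K$.

\begin{prop}
\label{prop:energy}
Assume that $\|\alpha\|<\varepsilon$, or that $\alpha$ is exact on $M$. Then for every $m\in\rr$ there is $E_m>0$ such that every stable curve of class $A$ through a point $(0,x)$ with $\theta(x)\geq m$ has energy at most $E_m$.
\end{prop}

\begin{proof}
The measures $\chi_i'(s)\,ds\,dt$ have mass one, and the first is supported in $D_1$. If $\|\alpha\|<\varepsilon$, then (\ref{eq:identity}) and Lemma~\ref{lem:osc} give
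$$E(f)\leq-\theta(x)+\tfrac12\,(E(f)+1)+\max|H|,$$
so that $E(f)\leq-2m+1+2\max|H|$.

If $\alpha$ is exact, then $\theta$ descends to $M$. It is constant on each of the finitely many components of $M\setminus K$, hence bounded. Then (\ref{eq:identity}) gives $E(f)\leq\sup|\theta|+\max|H|$.
\end{proof}

\subsection{Compactness}
\label{sec:compact}

The hypothesis that $J$ is confining is used only in the following lemma.

\begin{lem}
\label{lem:confine}
For every compact set $L\supset K$ and every $E>0$ there is a compact set $L'\supset L$ such that every stable curve of class $A$ and energy at most $E$ which meets $\tP_L$ is contained in $\tP_{L'}$.
\end{lem}

\begin{proof}
Choose a smooth function $\beta:M\to[0,1]$ equal to $0$ on $L$ and to $1$ outside a compact set $L_1\supset L$. It is invariant under the loop, so it defines a function on $\tP$. Let $L'\supset L_1$ be the compact set given by Definition~\ref{defn:conf} for $L_1$ and $E$.

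Let $f$ be a curve as in the statement. Choose $a\in(0,1)$ which is a regular value of $\beta\circ f$ on every component and is not attained at a node. Let $\Sigma$ be a connected component of $\{\beta\circ f\geq a\}$. The domain of $f$ is connected and $\beta\circ f$ vanishes somewhere, so $\Sigma$ has non-empty boundary. By (\ref{eq:product}), the projection of $f|_\Sigma$ to $M$ is a $J$-holomorphic map with boundary in $L_1$ and symplectic area at most $E$. Its image lies in $L'$. The rest of $f$ lies in $\tP_{L_1}$.
\end{proof}

\begin{prop}
\label{prop:compact}
Under either assumption of Proposition~\ref{prop:energy}, let $Q\subset\tM$ be compact. Then the stable curves of class $A$ which meet $\{0\}\times Q$ lie in one compact subset of $\tP$.
\end{prop}

\begin{proof}
These curves have energy at most $E_m$, where $m=\min_Q\theta$. Apply Lemma~\ref{lem:confine} to the union $L$ of $K$ and of the image of $Q$. It shows that all the curves lie in some $\tP_{L'}$.

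The form $\tau+\rho$ tames $\hJ$ uniformly on the compact set $P_{L'}$, hence on $\tP_{L'}$. Its integral on each curve is at most $E_m+1$, so the Riemannian areas of the curves are bounded. Moreover, the conclusion of Lemma~\ref{lem:mono} holds with uniform constants at all points of $\tP_{L'}$. These constants may depend on the loop. A connected curve of diameter $D$ passes through the centres of at least $\lfloor D/2r\rfloor$ disjoint balls of radius $r$, so the diameters of the curves in $\tP$ are bounded. They all meet the compact set $\{0\}\times Q$, and $\tP$ is complete.
\end{proof}

\section{Flux groups of open manifolds}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:closed}}

\noindent
\textit{\textbf{Proof of Theorem~\ref{thm:main}.}}
Let $\varepsilon$ be given by (\ref{eq:epsilon}). By Lemma~\ref{lem:osc}, it has the dependence claimed in (1) and (2). If one of the three assertions fails, there is a form $\alpha$ as in Section~\ref{sec:fibration} which either satisfies $\|\alpha\|<\varepsilon$ or is exact on $M$. Propositions~\ref{prop:energy} and~\ref{prop:compact} then apply, and we derive a contradiction.

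Let $L'$ be the set given by Lemma~\ref{lem:confine} for $L=K$ and for the bound $E_0$ of Proposition~\ref{prop:energy}. For $i=0,1$, choose a point $x_i\in U_i$ whose image in $M$ lies outside $L'$.

Let $f$ be a stable curve of class $A$ through $(0,x_i)$. Since $\theta(x_i)\geq0$, its energy is at most $E_0$. It is not contained in $\tP_{L'}$, so it does not meet $\tP_K$. Being connected, it lies in $S^2\times U_i$, where $H$ vanishes and $\theta$ is constant. The identity (\ref{eq:identity}) becomes
$$E(f)=-\theta(x_i).$$
\begin{itemize}
\item For $i=1$ this reads $E(f)=-b<0$, which is impossible. So no stable curve of class $A$ passes through $(0,x_1)$.
\item For $i=0$ it reads $E(f)=0$. By (\ref{eq:product}), the projection of $f$ to $U_0$ is then constant. So $S^2\times\{x_0\}$ is the only stable curve of class $A$ through $(0,x_0)$.
\end{itemize}

Join $(0,x_0)$ to $(0,x_1)$ by a path $\gamma$ in $\{0\}\times\tM$. By Proposition~\ref{prop:compact}, this path and all the stable curves of class $A$ which meet it lie in a compact set. Let $V\subset\tP$ be a relatively compact open neighbourhood of this set. The function $\theta$ is bounded on the part of $V$ over $D_1$. So for $R$ large enough, (\ref{eq:Omega}) shows that on $V$
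$$\Omega+R\rho=\tau+F\rho\qquad\text{with }F>0.$$
This form is closed and tames $\hJ$, hence is symplectic. The hypotheses of Theorem~\ref{thm:GW} hold for $V$, the path $\gamma$ and the class of $S^2\times\{x_0\}$ in $H_2(V;\zz)$. We obtain a stable curve of class $A$ through $(0,x_1)$, which is the desired contradiction. \hfill\qedsymbol\\

\noindent
\textit{\textbf{Proof of Corollary~\ref{cor:closed}.}}
A finite-dimensional subspace of $H^1_c(M;\rr)$ is the isomorphic image of a space of closed forms supported in one compact set $K_0$. Then $\|\cdot\|$ induces a norm on the subspace, and Theorem~\ref{thm:main}~(1) gives the first assertion.

For the second we argue as in \cite[Proposition 1.1]{LMP1}. Let $(\varphi_k)$ be the sequence. The maps $\varphi\circ\varphi_k^{-1}$ are supported in a fixed compact set $K_0$ and tend to the identity in the $C^1$-topology. For large $k$, in a Weinstein neighbourhood of the diagonal, the graph of $\varphi\circ\varphi_k^{-1}$ is the graph of a closed one-form $\alpha_k$ supported in $K_0$, and $\alpha_k\to0$. The graphs of $t\alpha_k$ define an isotopy ending at $\varphi\circ\varphi_k^{-1}$, whose flux is $[\alpha_k]$ up to a universal sign \cite[Section 10.2]{MS1}.

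Since $\varphi_l\circ\varphi_k^{-1}$ is Hamiltonian, $[\alpha_k-\alpha_l]$ belongs to $\Gamma$. By Theorem~\ref{thm:main}~(1), the class $[\alpha_k]$ is independent of $k$ for $k$ large. As $\alpha_k\to0$, this class pairs to zero with every closed $(2n-1)$-form, so it vanishes by Poincar\'e duality. Hence $\varphi\circ\varphi_k^{-1}$ is Hamiltonian, and so is $\varphi$. \hfill\qedsymbol

\begin{rem}
We do not know whether $\Gamma$ can be non-zero under the hypothesis of Theorem~\ref{thm:main}. The orbits of a compactly supported loop are contractible. On closed manifolds, there are loops with contractible orbits and non-zero flux \cite{McDuff88}.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:concave}}

The loops are obtained by dragging a small ball along a sphere. This idea was used by K\k{e}dra and McDuff to construct Hamiltonian loops on blow-ups (see \cite[Section 2.2]{McDuffSurvey}). We need the following version, which is proved in the appendix.

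\begin{lem}
\label{lem:drag}
Let $(X,\omega)$ be a closed simply connected symplectic manifold of dimension at least $4$, and let $p\neq q$ be points of $X$. Let $B\in\pi_2(X)$ satisfy $c_1(B)=0$. Then there is a loop of symplectomorphisms of $X$, equal to the identity on fixed neighbourhoods of $p$ and $q$, whose Hamiltonian $F_t$ satisfies
$$\int_0^1\bigl(F_t(q)-F_t(p)\bigr)\,dt=\pm\,\omega(B).$$
\end{lem}

To obtain the prescribed boundary we use two existence results. Contact structures are cooriented, and a cobordism from $Y_-$ to $Y_+$ has concave boundary $Y_-$ and convex boundary $Y_+$.

\begin{thm}
\label{thm:cobordisms}
Let $Y_-$ and $Y_+$ be non-empty closed contact manifolds of dimension $2n-1\geq3$, with $Y_-$ connected and overtwisted. There is a connected Liouville cobordism from $Y_-$ to $Y_+$ in each of the following cases:
\begin{description}
\item[a)] $n\geq3$, or $n=2$ and a component of $Y_+$ is overtwisted (Eliashberg and Murphy \cite[Theorem 1.1 and Remark 1.3]{EM});
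\item[b)] $n=2$ and $Y_+$ is connected (Etnyre and Honda \cite{EH}).
\end{description}
\end{thm}

\noindent
\textit{\textbf{Proof of Theorem~\ref{thm:concave}.}}
Since $G$ is dense, it is generated by its arbitrarily small positive elements. Since it is finitely generated, finitely many of them suffice. Equip $\cc P^n$ with a Fubini--Study form for which the area of a line belongs to $G$. Choose small positive generators $g_1,\dots,g_m$ of $G$ and a small positive $\delta\in G$. Let $X$ be the blow-up of $\cc P^n$ along disjoint balls of capacities
$$\delta,\quad\delta+g_1,\quad\dots,\quad\delta+g_m.$$
Then $X$ is simply connected and $\omega(H_2(X;\zz))\subset G$. Let $\ell_0,\dots,\ell_m$ be the classes of lines in the exceptional divisors. The classes $B_i=\ell_i-\ell_0$ are spherical, with $c_1(B_i)=0$ and $\omega(B_i)=g_i$. Lemma~\ref{lem:drag} gives $m$ loops, all equal to the identity on two disjoint Darboux balls centred at $p$ and $q$.

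There is a connected Liouville cobordism $(W_1,\lambda)$ from $Y$ to the disjoint union of two standard contact spheres. For $n\geq3$ it is given by Theorem~\ref{thm:cobordisms}~a). For $n=2$, take a cobordism from $Y$ to $Y\sqcup Y$ by a), and stack on it two cobordisms from $Y$ to the standard sphere, given by b). The Liouville forms match after rescaling and inserting pieces of the symplectization of $Y$.

Multiply $\lambda$ by a small positive constant. The contact forms that it induces on the two spheres are then those of two star-shaped hypersurfaces $S_p$ and $S_q$ inside the Darboux balls. Let $W_0$ be the complement in $X$ of the open star-shaped domains that they bound, and glue:
$$W=W_0\cup_{S_p\sqcup S_q}W_1.$$
This is a compact connected symplectic manifold with concave boundary $Y$. Let $M$ be its interior.

Choose a function $\eta$ on $W_0$ equal to $0$ near $S_p$ and to $1$ near $S_q$. Extend $d\eta$ by zero to $M$, and let $e\in H^1_c(M;\rr)$ be its class. Let $\ell$ be a closed curve which goes from $S_p$ to $S_q$ in $W_0$ and returns in $W_1$. The class $e$ is integral and $e(\ell)=1$.

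Each of our $m$ loops restricts to $W_0$ and extends by the identity to $M$. Normalize its Hamiltonian by $F_t(p)=0$. Then $F_t-F_t(q)\,\eta$ vanishes near $\partial W_0$ and extends by zero to a compactly supported function on $M$. So the flux of the $i$-th loop is
$$\Bigl(\int_0^1F_t(q)\,dt\Bigr)\,e=\pm\,g_i\,e.$$
This proves that $Ge\subset\Gamma$.

Conversely, suppose that $ae$ is the flux of a loop. Then $\pm a$ is the area of the torus swept out by $\ell$, so $a\in\omega(H_2(W;\zz))$. By the Mayer--Vietoris sequence, $H_2(W;\zz)$ is generated by classes coming from $W_0$ and from $W_1$. The periods of $\omega$ on $W_0$ lie in $G$, and $\omega$ is exact on $W_1$. Hence $a\in G$, and $\Gamma\cap\rr e=Ge$.

Finally, let $(\varphi_a)_{a\in\rr}$ be the flow of $X_{d\eta}$. By Proposition~\ref{prop:Banyaga}, $\varphi_a$ is Hamiltonian exactly when $a\in G$. As $G$ is a proper dense subgroup of $\rr$, the group $\Ham_c(M)$ is not closed. \hfill\qedsymbol

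\section*{Appendix: Proof of Lemma~\ref{lem:drag}}

Represent $B$ by a smooth map $w:[0,1]^2\to X$ which is equal to $p$ near the boundary of the square. Since $\dim X\geq4$, we may assume that $w$ avoids a closed ball $N_q$ centred at $q$. The obstruction to lifting $w$ to the bundle of symplectic frames, by a lift which is constant near the boundary, lies in $\pi_1(\mathrm{Sp}(2n))=\zz$ and is equal to $c_1(B)$. So there is such a lift.

Apply Moser's proof of the Darboux theorem, with parameters, to the exponential charts defined by these frames. For a small ball $N\subset\rr^{2n}$ centred at $0$, we obtain a smooth family of symplectic embeddings
$$\iota_{s,t}:N\longrightarrow X\setminus N_q,\qquad\iota_{s,t}(0)=w(s,t),$$
equal to a fixed embedding $\iota$ for $(s,t)$ near the boundary of the square.

The vector field $(\partial_s\iota_{s,t})\circ\iota_{s,t}^{-1}$ is symplectic on the ball $\iota_{s,t}(N)$. Let $k_{s,t}$ be its Hamiltonian, normalized to vanish at the centre. Let $N'\subset N$ be a smaller concentric ball, and let $\beta$ be a function with compact support in $N$ which is equal to $1$ on $N'$. For fixed $t$, let $(g_{s,t})_{s\in[0,1]}$ be the isotopy of $X$ generated by $(\beta\circ\iota_{s,t}^{-1})\,k_{s,t}$, extended by zero. Then:
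\begin{description}
\item[(i)] $g_{s,t}\circ\iota=\iota_{s,t}$ on $N'$;
\item[(ii)] $g_{s,t}$ is the identity on $N_q$;
\item[(iii)] $g_{s,t}$ is the identity of $X$ if $s=0$ or if $t$ is near $0$ or $1$.
\end{description}
So $\psi_t=g_{1,t}$ is a loop of symplectomorphisms, equal to the identity on $\iota(N')$ and on $N_q$. Since $X$ is simply connected, it is generated by a Hamiltonian $F_t$.

Let $\gamma$ be a path from $p$ to $q$. We have
$$\int_0^1\bigl(F_t(q)-F_t(p)\bigr)\,dt=\int_0^1\!\!\int_0^1\omega\bigl(\partial_t\psi_t(\gamma(r)),\,\partial_r\psi_t(\gamma(r))\bigr)\,dr\,dt.$$
Apply Stokes' formula to $\omega$ and the map $(s,t,r)\mapsto g_{s,t}(\gamma(r))$ on the cube $[0,1]^3$. The face $s=1$ contributes the integral above. By (i), the face $r=0$ is the map $w$ and contributes $\pm\,\omega(B)$. By (ii) and (iii), the map has rank at most one on the four other faces, which contribute nothing. This proves the lemma. \hfill\qedsymbol

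\end{document}
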